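\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\zz}{\mathbf{Z}}
\newcommand{\qq}{\mathbf{Q}}
\newcommand{\rr}{\mathbf{R}}
\newcommand{\cc}{\mathbf{C}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\call}{\mathcal{L}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\CS}{CS}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Knot 4--genus and a quartic form]{Knot 4--genus and a quartic form at the roots of the Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a unit root of the Alexander polynomial, the Levine--Tristram form of a knot has a kernel. We define a quartic form on this kernel and prove that it contributes to the signature bound on the topological 4--genus. The resulting bound is not controlled by the rank of an intersection form. In particular, one null-homologous twist can turn a ribbon knot into a knot of arbitrarily large topological 4--genus, and there are knots of every topological 4--genus that bound null-homologous disks in a punctured $S^2\times S^2$. The proof is a finite dimensional version of the count of reducible instantons, and it needs no smooth structure.
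\end{abstract}

\maketitle

\section{Introduction.}

Throughout this paper $g_4(K)$ denotes the topological 4--genus of a knot $K\subset S^3$, the least genus of an oriented locally flat surface in $B^4$ with boundary $K$. A lower bound on $g_4$ is also a lower bound on the smooth 4--genus.

The standard way to bound $g_4$ is to estimate the rank of a hermitian form. If $V$ is a Seifert matrix for $K$, then $(1-t)V+(1-t^{-1})V^T$ defines a class $w_K\in W(\qq(t))$, and this class has a representative of rank $2g_4(K)$. Evaluating the matrix at a unit complex number $\omega\neq 1$ gives the Levine--Tristram form. We write $\sigma_K(\omega)$ and $\eta_K(\omega)$ for its signature and nullity. Away from the roots of the Alexander polynomial $\Delta_K$ one has $2g_4(K)\ge|\sigma_K(\omega)|$; see \cite{murasugi, tristram, np}. Livingston~\cite{liv} used the jumps of the signature at the roots to define a stronger bound $r(w_K)\le 2g_4(K)$. He proved that the minimal rank of $4w$ is exactly $4r(w)$, so that modulo torsion nothing more can be obtained from the rank of $w_K$.

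Later bounds change the coefficients and keep the method. A surface of genus $g$ produces a 4--manifold with $H_1\cong\zz$ and $b_2=2g$, bounded by the zero surgery on $K$. The Casson--Gordon bounds of Gilmer~\cite{gilmer} and the $L^2$--signature bounds of \cite{cha, cmp} estimate twisted intersection forms of such manifolds. But a null-homologous disk in $B^4\#\, g(S^2\times S^2)$ produces such a manifold too. The least $g$ for which there is a locally flat disk of this kind is the {\it stabilizing number} $\mathrm{sn}(K)$, defined when the Arf invariant vanishes. Conway and Nagel~\cite{cn} showed that signatures and Casson--Gordon invariants bound $\mathrm{sn}$, that $\mathrm{sn}\le g_4$, and that this inequality can be strict. If all complements are required to have cyclic fundamental group, the two invariants become equal, by a theorem of Feller and Lewark~\cite{fl2}. McCoy~\cite{mccoy} showed that a null-homologous twist changes their common value by at most one.

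Our purpose is to give a lower bound on $g_4$ that is not controlled by $b_2$. In Section~\ref{secdef} we define a real quartic form $q$ on the kernel of the Levine--Tristram form. From it we obtain integers $\nu^\pm_K(\omega)$ between $0$ and $2\eta_K(\omega)$. If $\pm q$ is positive definite on a complex subspace of dimension $k$, then $\nu^\pm_K(\omega)\ge 2k$.

\vskip.1in
\noindent{\bf Theorem A.} {\it For every knot $K$, every unit complex number $\omega\ne1$, and either choice of sign,
$$2g_4(K)\ \ge\ \pm\sigma_K(\omega)-\eta_K(\omega)+\nu^\pm_K(\omega).$$}

Thus the directions in the kernel on which $q$ is positive count as if they were positive eigenvalues. The theorem says nothing new when $\Delta_K$ has no unit roots. When there are such roots it can be sharp for knots with $w_K=0$.

\vskip.1in
\noindent{\bf Theorem B.} {\it For each $n\ge1$ there is a ribbon knot $R$ and an unknotted curve $\gamma$, having linking number zero with $R$, with the following property. If $R_m$ is the result of $m\neq0$ full twists along $\gamma$, then
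$$g_4(jR_m)=jn\quad\text{for all } j\ge1.$$
The knot $R_1$ bounds a smooth null-homologous disk in a punctured $\overline{\cc P}{}^2$, and $R_2$ bounds one in a punctured $S^2\times S^2$. In particular, $\mathrm{sn}(R_2)=1$ and $g_4(R_2)=n$.}
\vskip.1in

So $g_4$ is not bounded by any function of the stabilizing number, and McCoy's theorem has no analog for $g_4$. Theorem A also applies to small knots. For $K=T_{2,3}\,\#\,6_2\,\#-T_{3,4}$ the rank of the Witt class gives $g_4(4K)\ge4$, while Theorem A gives $g_4(4K)\ge6$.

Several ideas in the proof come from elsewhere. Deformations of abelian representations at roots of $\Delta_K$ were studied by Frohman--Klassen~\cite{fk} and Herald~\cite{herald}. Deriving a contradiction from a single reducible connection is the method of Donaldson~\cite{don} and Fintushel--Stern~\cite{fs}. The closest earlier work is that of Daemi--Scaduto~\cite{ds} and Imori~\cite{imori}, who use singular instantons and the Chern--Simons functional to constrain smooth surfaces. In place of the anti-self-duality equation we use the device of Borisov--Joyce~\cite{bj}, introduced for Calabi--Yau fourfolds (see also~\cite{ot}), of discarding a negative definite half of a system of equations.

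\vskip.1in
\noindent{\bf Outline} Section~\ref{secparity} contains an elementary parity principle and describes how it will be used. Section~\ref{secdef} defines $q$ and $\nu^\pm$. In Section~\ref{seclattice} we identify $q$ as a term in a Chern--Simons integral. Section~\ref{sechalf} sets up the equations, and Section~\ref{secbound} proves Theorem A. Section~\ref{secrealize} has a realization result, which implies Theorem B. Section~\ref{secapps} treats the stable 4--genus and the example above. Standard facts about the exterior of a surface are collected in an appendix.

\section{A parity principle.}\label{secparity}

If an involution acts on a vector space $E$, we write $E^\pm$ for its $\pm1$ eigenspaces.

\begin{lemma}\label{lemparity}
Let $U$ be a smooth manifold without boundary, with a smooth involution. Let $E\to U$ be an equivariant vector bundle and $S$ a smooth equivariant section with compact zero set. Suppose that exactly one zero $p$ is a fixed point, and that $dS_p\colon (T_pU)^+\to E_p^+$ is an isomorphism. Then $\dim (T_pU)^-\le\dim E_p^-$.
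\end{lemma}

\begin{proof}
Suppose not. Add to $E$ trivial line bundles on which the involution acts by $-1$, and give $S$ zero components in them, until $\dim (T_pU)^-=\dim E_p^-+1$. In equivariant coordinates near $p$, add to $S$ an invariant cutoff function times a generic linear map $(T_pU)^-\to E_p^-$. This does not alter $S$ on the fixed set, and it makes $dS_p$ surjective, with kernel a line in $(T_pU)^-$.

The zeros at which $S$ is not transverse now form a compact set on which the involution is free. An equivariant perturbation with compact support in the free part makes $S$ transverse everywhere. The zero set is then a closed 1--manifold with an involution whose only fixed point is $p$. But the involution reverses the circle through $p$, so it has a second fixed point on that circle.
\end{proof}

Let $W$ be the exterior of a surface bounded by $K$. The proof of Theorem A has four steps.
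\begin{enumerate}
\item Flat $SO(3)$--connections on a finite complex homotopy equivalent to $W$ are the solutions of finitely many equations. On the boundary we prescribe a family of nearly flat connections, with $\nu^-$ parameters, on which the Chern--Simons integral is positive (Section~\ref{seclattice}).
\item Poincar\'e duality provides a bundle of equations on which the cup product is essentially negative definite. We discard these (Section~\ref{sechalf}).
\item By Stokes' theorem, neither the new parameters nor the loss of equations creates new solutions near the old ones. So the solution set stays compact (Section~\ref{secbound}).
\item Conjugation by a half turn is an involution which fixes only the abelian solution. Lemma~\ref{lemparity} then gives the inequality.
\end{enumerate}

\section{Definition of $q$ and $\nu^\pm$.}\label{secdef}

Fix an oriented knot $K$ and a unit complex number $\omega\ne1$. Let $\cc_\omega$ be the flat hermitian line bundle on $S^3-K$ with holonomy $\omega$ around a meridian, and set
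$$H=H_K=H^1_c(S^3-K;\cc_\omega).$$
The peripheral torus is acyclic with these coefficients, so $H\cong H^1(S^3-K;\cc_\omega)$. Let $F$ be a Seifert surface. The Mayer--Vietoris sequence for cutting along $F$ shows that restriction $H\to H^1(S^3-F;\cc)$ is injective, and identifies its image with the kernel of the Levine--Tristram form. Thus $\dim_\cc H=\eta_K(\omega)$.

Represent $z\in H$ by a closed, compactly supported 1--form $a$ with values in $\cc_\omega$. Then
$$\beta(a)=\tfrac i2\,a\wedge\bar a$$
is a closed real 2--form on $S^3$. Choose a real 1--form $u$ on $S^3$ with $du=\beta(a)$.

\begin{definition}
Set $h(z)=\int_K u$ and $q(z)=\int_{S^3}u\wedge du$.
\end{definition}

The second integral is the one in Whitehead's formula for the Hopf invariant~\cite{whitehead}.

\begin{lemma}\label{lemdefined}
The numbers $h(z)$ and $q(z)$ depend only on $z$.
\end{lemma}

\begin{proof}
Independence of $u$ follows from Stokes' theorem. Let $a_t=a+t\,df$, where $f$ is a compactly supported section of $\cc_\omega$. Then $\frac{d}{dt}\beta(a_t)=dv_t$, where $v_t=\frac i2(f\bar a_t-\bar f a_t)$. We can therefore choose primitives $u_t$ with $\dot u_t=v_t$. Since $v_t$ vanishes near $K$, the integral $\int_Ku_t$ is constant. The derivative of $\int u_t\wedge du_t$ is $2\int v_t\wedge\beta(a_t)$, and this vanishes because $a_t\wedge a_t=\bar a_t\wedge\bar a_t=0$.
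\end{proof}

We may choose $a$ linearly in $z$, and $u$ linearly in $\beta(a)$. Hence $h$ and $q$ are homogeneous real polynomials on $H$, of degrees two and four.

\begin{definition}
Let $O^\pm=\{z\in H\ |\ h(z)\ne0 \text{ or } \pm q(z)>0\}$. Then $\nu^\pm_K(\omega)$ is the largest $d\ge0$ for which there is a continuous odd map $S^{d-1}\to O^\pm$.
\end{definition}

Here $S^{-1}$ is empty. The sets $O^\pm$ are open, are invariant under multiplication by nonzero scalars, and do not contain $0$. By the Borsuk--Ulam theorem, $\nu^\pm\le2\eta$.

\vskip.1in
\noindent{\bf Mirrors and sums} Reversing the orientation of $S^3$ changes the signs of $\sigma$ and $q$ and preserves $h^2$, so it interchanges $\nu^+$ and $\nu^-$. Reversing $K$ replaces $a$ with $\bar a$, and preserves $q$ and $h^2$.

For a connected sum, $H_{K\#J}=H_K\oplus H_J$. Classes in the two summands are represented by forms $a$ supported in disjoint open balls, and each $\beta(a)$ has a primitive supported in its own ball. It follows that $h$ and $q$ are additive.

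\vskip.1in
\noindent{\bf The zero surgery} Let $M$ be the zero surgery on $K$. The surgery solid torus is acyclic over $\cc_\omega$, so extension by zero identifies $H$ with $H^1(M;\cc_\omega)$. Let $\theta$ be a closed 1--form dual to the capped Seifert surface. Then
\begin{equation}\label{eqh}
h(z)=\int_M\theta\wedge\beta(a).
\end{equation}
If $h(z)=0$, then $u$ is exact near $K$ and can be chosen to vanish there. In this case
\begin{equation}\label{eqq}
q(z)=\int_M u\wedge du,\qquad\text{where } du=\beta(a) \text{ on } M.
\end{equation}
By the proof of Lemma~\ref{lemdefined}, these formulas hold for any representative $a$ on $M$ and any primitive $u$. The same proof allows forms that are only piecewise smooth with respect to a smooth triangulation.

Suppose that $\omega$ is a simple root of $\Delta_K$, so that $\dim_\cc H=1$. Cup product with $\theta$ is, up to a scalar, the Bockstein associated to the module $\cc[t]/(t-\omega)^2$. It is injective on $H$ because the root is simple (compare~\cite{milnor}). By \eqref{eqh} and Poincar\'e duality, $h(z)\ne0$ for $z\neq0$. We then define the real number
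$$c_K(\omega)=q(z)/h(z)^2,$$
which does not depend on $z\ne0$.

\subsection{Example}\label{extorus} For the positive torus knot $T_{k,l}$ and any root $\omega$ of its Alexander polynomial,
$$c_{T_{k,l}}(\omega)=\frac1{kl}.$$
To see this, view the knot as a regular orbit of the circle action on $S^3\subset\cc^2$ generated by $Y=2\pi(k\,\partial_{\vartheta_1}+l\,\partial_{\vartheta_2})$, where $(r_j,\vartheta_j)$ are polar coordinates. Regular orbits have linking number $kl$, and $\omega^{kl}=1$, so parallel transport lifts the action to $\cc_\omega$. By averaging we can take $a$ and $u$ to be invariant. Then $a(Y)$ is a parallel section of $\cc_\omega$, and so is zero. It follows that $u(Y)$ is constant, and the constant is $h=h(z)$.

Let $\zeta=\frac1{2\pi}(r_1^2\,d\vartheta_1/k+r_2^2\,d\vartheta_2/l)$, so that $\zeta(Y)=1$. The forms $u-h\zeta$, $du$ and $d\zeta$ are annihilated by contraction with $Y$, and a 3--form with that property is zero. Stokes' theorem now gives
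$$q(z)=h^2\int_{S^3}\zeta\wedge d\zeta=h^2\int_{B^4}d\zeta\wedge d\zeta=\frac{h^2}{kl}.$$

\section{Lattice connections and the Chern--Simons integral.}\label{seclattice}

Let $G=SO(3)$. Its Lie algebra is $\lie=\rr^3=\cc\oplus\rr$, with the cross product and the usual inner product. Let $T\subset G$ be the group of unit complex numbers, acting on the first summand, and let $\tau=-1\in T$. For a $\cc$--valued 1--form $a$ we have $\frac12[a\wedge a]=\beta(a)$.

Let $Z$ be a finite simplicial complex with ordered vertices. A {\it connection} $A$ assigns an element $A_{uv}\in G$ to each oriented edge, with $A_{vu}=A_{uv}^{-1}$. We put $A_{uu}=1$. The connection is {\it flat} if $A_{uv}A_{vw}A_{wu}=1$ for every triangle. If $A$ is close to a flat connection, its {\it curvature} is the $\lie$--valued 2--cochain
$$F(A)_{uvw}=\log(A_{uv}A_{vw}A_{wu}),\qquad u<v<w.$$
For a $\lie$--valued $k$--cochain $c$, set
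$$(\delta_Ac)_{v_0\cdots v_{k+1}}=A_{v_0v_1}c_{v_1\cdots v_{k+1}}+\sum_{i\ge1}(-1)^ic_{v_0\cdots v_{i-1}v_{i+1}\cdots v_{k+1}}.$$
A flat connection $\rho$ defines a flat bundle $\lie_\rho$, and $\delta_\rho$ is the coboundary with coefficients in that bundle. In the coordinates $A_{uv}=\exp(a_{uv})\rho_{uv}$, $u<v$, the derivative of $F$ at $\rho$ is $\delta_\rho$.

By a form on $Z$ we mean a family of smooth forms on the closed simplices, compatible under restriction to faces. Stokes' theorem holds for simplicial chains. Each cochain $c$ with coefficients in a flat bundle has a Whitney form $\hat c$. The map $c\mapsto\hat c$ is a chain map, commutes with restriction to subcomplexes, and induces an isomorphism on cohomology that takes cup products to wedge products~\cite{whitney, dupont}. In barycentric coordinates and a flat trivialization, the Whitney form of a 1--cochain is $\sum_{u<v}c_{uv}(t_u\,dt_v-t_v\,dt_u)$.

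\begin{lemma}\label{leminterp}
Let $\rho$ be flat. For $A$ near $\rho$ there is a 1--form $\xi(A)$ with values in $\lie_\rho$, depending smoothly on $A$, with the following properties. Write $R(A)=d\xi+\frac12[\xi\wedge\xi]$.
\begin{enumerate}
\item On each simplex, $\xi(A)$ depends only on the restrictions of $A$ and $\rho$. The construction commutes with conjugation by elements of $G$.
\item $\xi(\rho)=0$, and the derivative of $\xi$ at $\rho$ is $a\mapsto\hat a$.
\item $R(A)$ vanishes on every simplex on which $A$ is flat.
\item Both $R(A)-\widehat{F(A)}$ and $\delta_\rho F(A)$ are $O(|A-\rho|\,|F(A)|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a simplex with first vertex $0$, trivialize the bundle using $\rho$. That is, replace $A_{uv}$ with $\rho_{0u}A_{uv}\rho_{v0}$, which is close to $1$. For a matrix $X$ near $G$, let $\pi(X)\in G$ be the orthogonal factor in its polar decomposition. Then $\pi(gXg')=g\pi(X)g'$ for $g,g'\in G$. Define
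$$k_u=\pi\Big(\sum_v t_vA_{uv}\Big),\qquad \xi=\sum_u t_u\,k_u^{-1}dk_u.$$
A different flat trivialization conjugates these by a constant, and on a face the terms involving the other vertices drop out. So $\xi$ is a well defined form, and (1) holds. If $A_{uv}=\exp(a_{uv})$, then to first order $\xi=\sum_{u,v}a_{uv}t_u\,dt_v$, which is (2). If $A$ is flat on the simplex, then $k_u=A_{u0}k_0$ and $\xi=k_0^{-1}dk_0$, which gives (3).

For (4), use the $A_{0v}$ and the $F(A)_{0vw}$ as coordinates on the connections near $\rho$ on the simplex. Each of the two expressions is a smooth function of these coordinates, and vanishes when all $F(A)_{0vw}$ are zero. Each has zero derivative at $\rho$, since $d\hat a=\widehat{\delta_\rho a}$ and $\delta_\rho^2=0$. Taylor's theorem gives the estimate.
\end{proof}

For a closed oriented 3--manifold $Y\subset Z$, and $A$ near $\rho$, define
$$\CS_Y(A)=\int_Y\langle\xi\wedge d\xi\rangle+\tfrac13\langle\xi\wedge[\xi\wedge\xi]\rangle,\qquad \xi=\xi(A).$$
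We use two standard identities. The exterior derivative of the integrand is $\langle R\wedge R\rangle$. Along a path of connections, the derivative of $\CS_Y$ is $2\int_Y\langle\dot\xi\wedge R\rangle$.

Now give the zero surgery $M$ a smooth triangulation. Let $\alpha$ be a flat $T$--valued connection with holonomy $\omega$ around the meridian, so that $\lie_\alpha=\cc_\omega\oplus\rr$. From now on $\theta$ denotes a real simplicial cocycle dual to the capped Seifert surface. Fix a real 2--cocycle $\Theta$ with $\int_M\hat\theta\wedge\hat\Theta=1$.

\begin{lemma}\label{lemboundary}
There is a homogeneous quartic polynomial $P$ on $H$, equal to $-q$ on the set $\{h=0\}$, with the following property. For each $L\in\rr$ there is a smooth family $B_L(z)$, $z\in H$, of connections on $M$, such that $B_L(0)=\alpha$, $B_L(-z)=\tau B_L(z)\tau^{-1}$, and
\begin{align*}
F(B_L(z))&=h(z)\,\Theta+O(|z|^3),\\
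\CS_M(B_L(z))&=2L\,h(z)^2+P(z)+O(|z|^5).
\end{align*}
\end{lemma}

\begin{proof}
Choose cocycles $a(z)\in C^1(M;\cc_\omega)$ representing $z$, linearly in $z$. The curvature of $\exp(a(z))\alpha$ has no linear term. Its quadratic term $c(z)$ is a sum of brackets of elements of $\cc$, so it is $\rr$--valued, and it is a cocycle by Lemma~\ref{leminterp}(4). Since $\Theta$ spans $H^2(M;\rr)$, there are a real 1--cochain $u(z)$ and a number $h'(z)$, both quadratic in $z$, with $\delta u(z)+c(z)=h'(z)\Theta$. Put
$$B_L(z)=\exp\big(a(z)+u(z)+Lh'(z)\theta\big)\,\alpha.$$
This has the stated symmetry, and its curvature is $h'(z)\Theta+O(|z|^3)$.

By Lemma~\ref{leminterp}(2),
$$\xi(B_L(z))=\hat a+v_L+O(|z|^3),\qquad v_L=v_0+Lh'(z)\hat\theta,$$
where $v_0$ is quadratic in $z$ and independent of $L$. The symmetry shows that $v_L$ is fixed by $\tau$, so it is $\rr$--valued. Comparing quadratic terms in Lemma~\ref{leminterp}(4) gives
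$$dv_0+\beta(\hat a)=h'(z)\hat\Theta.$$
Multiply by $\hat\theta$ and integrate. By \eqref{eqh}, $h'=h$.

We now expand $\CS_M$. The closed form $\hat a$ contributes nothing to $\int\langle\xi\wedge d\xi\rangle$. Also $\langle\hat a\wedge[\hat a\wedge\hat a]\rangle=0$, since $\cc$ is orthogonal to $\rr$. Up to $O(|z|^5)$ we are left with
$$\int_M v_L\wedge dv_L+2v_L\wedge\beta(\hat a)=2Lh(z)^2+P(z),$$
where $P(z)=\int_M v_0\wedge dv_0+2v_0\wedge\beta(\hat a)$. If $h(z)=0$, then $\beta(\hat a)=-dv_0$, and $P(z)=-\int_M v_0\wedge dv_0=-q(z)$ by \eqref{eqq}.
\end{proof}

\section{Discarding half of the equations.}\label{sechalf}

It costs nothing to replace $B^4$ with a definite manifold. In this section and the next, $X$ is a compact connected oriented topological 4--manifold with $\partial X=S^3$, with $H_1(X;\zz)=0$, and with negative definite intersection form, possibly of rank zero. We assume that $K$ bounds a connected, oriented, null-homologous, locally flat surface of genus $g$ in $X$.

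From these data the appendix constructs a compact connected oriented 4--manifold $W$ with the following properties. Here $\Sigma_g$ is the closed surface of genus $g$, and $\sign_\omega$ is the signature of the hermitian intersection form with coefficients in $\cc_\omega$.
\begin{itemize}
\item[(W1)] $\partial W=M\sqcup N$, where $N\cong\Sigma_g\times S^1$. The circle factor of $N$ is freely homotopic in $W$ to the meridian $\mu\subset M$, and $H_1(W;\zz)\cong\zz$ is generated by $\mu$.
\item[(W2)] $\chi(W)+\sign(W)=2g$.
\item[(W3)] $\sign_\omega(W)=\sign(W)+\sigma_K(\omega)$.
\item[(W4)] $W$ is homotopy equivalent, relative to its boundary, to a finite simplicial complex $Z$ that contains smoothly triangulated copies of $M$ and $N$ as disjoint subcomplexes.
\end{itemize}

Write $\partial=M\sqcup N$, and fix a simplicial 4--chain $[Z]$ representing the fundamental class of $(Z,\partial)$. Let $c_k$ be the number of $k$--simplices of $Z$ that are not in $\partial$.

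Let $\call$ be a flat real orthogonal bundle of rank $k$ on $Z$. On 2--cochains with coefficients in $\call$, define the quadratic form
$$I(f)=\int_{[Z]}\langle\hat f\wedge\hat f\rangle.$$
Let $C=C^2(Z,\partial;\call)$. On the cocycles in $C$, the form $I$ induces the intersection form of $W$ with coefficients in $\call$. Let $b^+$ and $b^-$ be the positive and negative indices of that form, and set
$$i^\pm=\rank(\delta|_C)+b^\pm,\qquad e=\dim H^1(\partial;\call)-\dim H^0(\partial;\call).$$

\begin{lemma}\label{lemcount}\
\begin{enumerate}
\item For every $\lambda\ge0$, the form $I(f)\pm\lambda|\delta f|^2$ on $C$ has at most $i^\pm$ eigenvalues of sign $\pm$. It has exactly $i^\pm$ of them when $\lambda$ is large.
\item $\dim C-i^\mp=k(c_1-c_0)+\frac12\big(e+k\chi(W)\pm(b^+-b^-)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we treat the negative sign. A negative definite subspace meets $\ker\delta$ in dimension at most $b^-$, so it has dimension at most $i^-$. Conversely, take the sum of a maximal negative definite subspace of $\ker\delta$ and a complement of $\ker\delta$. On this sum the form is negative definite for large $\lambda$.

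For (2), let $n_j=\dim H^j(Z,\partial;\call)$. Since $n_0=0$, the space of cocycles in $C$ has dimension $k(c_1-c_0)+n_2-n_1$. The radical of the intersection form is the kernel $J$ of $H^2(Z,\partial)\to H^2(Z)$, and there is an exact sequence
$$0\to H^0(Z)\to H^0(\partial)\to H^1(Z,\partial)\to H^1(Z)\to H^1(\partial)\to J\to0.$$
By duality $H^0(Z)$ and $H^1(Z)$ have dimensions $n_4$ and $n_3$. Thus
$$n_2-b^+-b^-=\dim J=e+n_1-n_3+n_4.$$
Substituting $-n_1+n_2-n_3+n_4=k\chi(W)$ gives $2(n_2-n_1)=e+k\chi(W)+b^++b^-$. Statement (2) follows, because $\dim C-i^\mp$ is the dimension of the space of cocycles minus $b^\mp$.
\end{proof}

Choose spanning trees in $M$ and $N$, and extend them to a spanning tree of $Z$. Exactly $c_0+1$ edges of this tree are not in $\partial$. Let $\alpha$ be the flat $T$--valued connection on $Z$ that is trivial on the tree and has holonomy $\omega$ around $\mu$.

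Let $\calb$ be the set of flat connections on $N$, trivial on its tree, whose holonomy consists of rotations about a single axis and is nontrivial on the circle factor. Such a connection is given by a unit vector in $\rr^3$ and a character $H_1(N)\to S^1$ that is nontrivial on the circle factor. This pair is unique up to simultaneously reversing the vector and inverting the character. Hence $\calb$ is a smooth manifold of dimension $2+(2g+1)$.

Let $\calr$ be the set of flat connections $\rho$ on $Z$, trivial on the tree, with $\rho|_M=\alpha|_M$ and $\rho|_N\in\calb$. By (W1), the condition on $M$ already forces the holonomy around the circle factor to be conjugate to $\omega$. The remaining conditions are closed, so $\calr$ is compact. It contains $\alpha$ and is invariant under conjugation by $\tau$.

For each $\rho\in\calr$, the space $C^2(Z,\partial;\lie_\rho)$ is the same vector space $C=\lie^{c_2}$. We write $I_\rho$ and $i^\pm(\rho)$ for the form and the integers associated to $\call=\lie_\rho$.

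\begin{lemma}\label{lembundle}
There are constants $\lambda,\kappa>0$, an open and closed subset $\calr_0\subset\calr$ containing $\alpha$, and a smooth family of subspaces $D_A\subset C$, defined for all connections $A$ near $\calr_0$, such that:
\begin{enumerate}
\item $\calr_0$ is invariant under $\tau$, and $D_{\tau A\tau^{-1}}=\tau D_A$.
\item $I_\rho(f)-\lambda|\delta_\rho f|^2\le-\kappa|f|^2$ for all $\rho\in\calr_0$ and $f\in D_\rho$.
\item The dimensions of $D_\alpha^+$ and $D_\alpha^-$ are the values of $i^-$ for $\call=\rr$ and $\call=\cc_\omega$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compute $e$. On $M$ the bundle $\lie_\rho$ is $\cc_\omega\oplus\rr$, and the two summands contribute $2\eta_K(\omega)$ and $0$. On $N$ it is the sum of a complex line bundle, which is acyclic by the K\"unneth formula, and a trivial real line, which contributes $2g$. So $e$ is independent of $\rho\in\calr$. By Lemma~\ref{lemcount}(2), so is $i^+(\rho)+i^-(\rho)$.

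Definiteness on a subspace is an open condition, so Lemma~\ref{lemcount}(1) shows that $i^+$ and $i^-$ are lower semicontinuous on $\calr$. Their sum is constant, so both are locally constant. Let $\calr_0$ be the set on which $i^-(\rho)=i^-(\alpha)$.

Put $I^\lambda_\rho(f)=I_\rho(f)-\lambda|\delta_\rho f|^2$. If this form has $i^-(\alpha)$ negative eigenvalues at some $\rho\in\calr_0$, the same holds for nearby $\rho$ and for larger $\lambda$. By compactness, one $\lambda$ works on all of $\calr_0$, and there is a $\kappa>0$ such that all the negative eigenvalues are at most $-2\kappa$.

To evaluate $I_\rho$ on a 4--simplex, one transports the values of $f$ to the first vertex by the elements $\rho_{0u}$ and applies a fixed quadratic form. Using $A_{0u}$ instead, we obtain a form $I_A^\lambda$ for every connection $A$, depending smoothly and equivariantly on $A$. For $A$ near $\calr_0$, the number $-\kappa$ is not an eigenvalue. Let $D_A$ be the sum of the eigenspaces with eigenvalue less than $-\kappa$. This gives (1) and (2).

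At $\alpha$ everything splits according to $\lie_\alpha=\cc_\omega\oplus\rr$. The upper bound of Lemma~\ref{lemcount}(1) holds on each summand and is attained on their sum. So it is attained on each, which is (3).
\end{proof}

\section{$\nu^\pm$ bounds $g_4$.}\label{secbound}

Theorem A follows by applying the next result, with $X=B^4$, to $K$ and to its mirror image.

\begin{theorem}\label{thmmain}
Let $X$ be a compact connected oriented negative definite topological 4--manifold with $\partial X=S^3$ and $H_1(X;\zz)=0$. If $K$ bounds a connected, oriented, null-homologous, locally flat surface of genus $g$ in $X$, then
$$\nu^-_K(\omega)\le2g+\sigma_K(\omega)+\eta_K(\omega).$$
\end{theorem}

\begin{proof}
Let $d=\nu^-_K(\omega)$. Since $O^-$ is an open cone, there is a smooth odd map $\phi\colon S^{d-1}\to O^-$ with values in the unit sphere of $H$. Define $\Phi\colon\rr^d\to H$ by $\Phi(0)=0$ and $\Phi(x)=e^{-1/|x|^2}\phi(x/|x|)$. This map is smooth and odd, and vanishes only at $0$.

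\vskip.05in
{\it Choice of $L$.} Extend $\Theta$ by zero to a cochain on $Z$. Suppose that $\rho\in\calr_0$, $f\in D_\rho$, $t\in\rr$, and $\delta_\rho(f+t\Theta)=0$. Lemma~\ref{lembundle}(2) gives $I_\rho(f)\le-\kappa|f|^2+\lambda t^2|\delta_\rho\Theta|^2$. The other terms in $I_\rho(f+t\Theta)$ are bounded by constant multiples of $|t||f|$ and $t^2$. So there is a constant $C_0$, independent of $\rho$, $f$ and $t$, such that
\begin{equation}\label{equpper}
I_\rho(f+t\Theta)\le-\tfrac\kappa2|f|^2+C_0t^2.
\end{equation}
On the image of $\phi$, the polynomial $P$ of Lemma~\ref{lemboundary} is positive wherever $h$ vanishes. That image is compact, so we can fix $L$ so large that
\begin{equation}\label{eqlower}
(2L-C_0)h^2+P>0\quad\text{on the image of }\phi.
\end{equation}

\vskip.05in
{\it The section.} There are $c_1-c_0-1$ edges that lie neither in $\partial$ nor in the tree. Let
$$U=\rr^d\times\calb\times G^{\,c_1-c_0-1}.$$
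A point of $U$ with first coordinate $x$ determines a connection $A$ on $Z$. It is $B_L(\Phi(x))$ on $M$, is given by the second coordinate on $N$, is trivial on the other edges of the tree, and is given by the last coordinates on the remaining edges. An involution acts on $U$ by $x\mapsto-x$ on the first factor and by conjugation by $\tau$ on the others. It replaces $A$ with $\tau A\tau^{-1}$. We identify $\calr$ with the set of points of $U$ at which $x=0$ and $A$ is flat.

Let $F^\circ(A)\in C$ be the part of $F(A)$ supported on triangles not in $\partial$. On an invariant neighborhood of $\calr_0$ in $U$, define an equivariant bundle and section by
$$E_A=C/D_A,\qquad S(A)=F^\circ(A) \bmod D_A.$$

\vskip.05in
{\it There are no new zeros.} We claim that on a smaller invariant neighborhood the zero set of $S$ is exactly $\calr_0$. If not, there is a sequence of zeros outside $\calr$ that converges to some $\rho\in\calr_0$. Let $x_n$ be their first coordinates and $A_n$ the connections. Put $\epsilon_n=|\Phi(x_n)|$ and
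$$s_n=|F^\circ(A_n)|+\epsilon_n^2>0.$$
Write $\Phi(x_n)=\epsilon_ny_n$, with $y_n$ in the image of $\phi$. After passing to a subsequence,
$$F^\circ(A_n)/s_n\to f\in D_\rho,\qquad \epsilon_n^2/s_n\to c,\qquad y_n\to y,$$
where $|f|+c=1$. (If $d=0$, then $c=0$ and the terms involving $y$ are to be omitted.) The curvature of $A_n$ vanishes on $N$, and on $M$ it is given by Lemma~\ref{lemboundary}. Hence
$$F(A_n)/s_n\to\tilde f=f+c\,h(y)\Theta.$$
Apply Lemma~\ref{leminterp} at $\rho$. By part (4), $\delta_\rho\tilde f=0$, and $R(A_n)/s_n$ converges uniformly to the Whitney form of $\tilde f$. By Stokes' theorem,
$$I_\rho(\tilde f)=\lim s_n^{-2}\int_{[Z]}\langle R(A_n)\wedge R(A_n)\rangle=\lim s_n^{-2}\big(\CS_M(A_n)+\CS_N(A_n)\big).$$
For large $n$, the connection $A_n|_N$ is joined to $\rho|_N$ by a short smooth path in the manifold $\calb$. Along this path $R=0$, so $\CS_N(A_n)=0$. Since $\rho|_M=\alpha|_M$, Lemma~\ref{lemboundary} evaluates the other term, and we find
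$$I_\rho(\tilde f)=c^2\big(2Lh(y)^2+P(y)\big).$$
Combining this with \eqref{equpper} gives
$$c^2\big((2L-C_0)h(y)^2+P(y)\big)+\tfrac\kappa2|f|^2\le0.$$
By \eqref{eqlower}, $c=0$ and $f=0$. This contradicts $|f|+c=1$, and the claim is proved.

\vskip.05in
{\it The fixed zero.} A fixed point of $\calr_0$ has holonomy in $O(2)$, the centralizer of $\tau$. The induced map $H_1(W)\to O(2)/T$ is trivial on $\mu$, and so is trivial. The holonomy therefore lies in $T$, and by (W1) the point is $\alpha$.

The space $(T_\alpha U)^+$ consists of the real 1--cochains $u$ on $Z$ that vanish on $M$ and on the tree and are closed on $N$. On this space $dS(u)=\delta u \bmod D_\alpha$. The relative cocycle $\delta u$ is exact on $Z$, so $I_\alpha(\delta u)=0$. If it lies in $D_\alpha$, then it is zero by Lemma~\ref{lembundle}(2). In that case $u$ is a cocycle that vanishes on $\mu$ and on the tree, and so $u=0$. Thus $dS$ is injective on $(T_\alpha U)^+$.

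Of the dimensions of $\calb$ at $\alpha$, the $2g+1$ that vary the character are invariant and the two that move the axis are anti-invariant. Using Lemma~\ref{lemcount}(2), Lemma~\ref{lembundle}(3), (W2) and (W3), we have:
\begin{itemize}
\item $\dim(T_\alpha U)^+=(2g+1)+(c_1-c_0-1)=(c_1-c_0)+2g$,
\item $\dim E_\alpha^+=(c_1-c_0)+\frac12\big(2g+\chi(W)+\sign(W)\big)=(c_1-c_0)+2g$,
\item $\dim(T_\alpha U)^-=d+2+2(c_1-c_0-1)=2(c_1-c_0)+d$,
\item $\dim E_\alpha^-=2(c_1-c_0)+\eta_K(\omega)+\chi(W)+\sign_\omega(W)$\\
$\phantom{\dim E_\alpha^-}=2(c_1-c_0)+\eta_K(\omega)+2g+\sigma_K(\omega)$.
\end{itemize}
The first two lines show that $dS\colon(T_\alpha U)^+\to E_\alpha^+$ is an isomorphism. The zero set $\calr_0$ is compact, so Lemma~\ref{lemparity} applies. The last two lines then give $d\le2g+\sigma_K(\omega)+\eta_K(\omega)$.
\end{proof}

\section{Realization result.}\label{secrealize}

Let $R$ be a knot, and let $\gamma$ be a curve in its complement that is unknotted in $S^3$. We write $R_m\subset S^3$ for the image of $R$ after $-1/m$ surgery on $\gamma$, that is, the result of $m$ full twists along $\gamma$. We show that a single twist can make $q$ definite.

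\begin{theorem}\label{thmrealize}
Let $R$ be a knot and $\omega$ a unit root of $\Delta_R$. There is an unknotted curve $\gamma$, having linking number zero with $R$, such that for every $m\ne0$ the knot $R_m$ has a Seifert matrix in common with $R$, and its quartic form at $\omega$ is definite, with the sign of $m$. Consequently, for all $j\ge1$,
$$2g_4(jR_m)\ge j\big(\sign(m)\,\sigma_R(\omega)+\eta_R(\omega)\big).$$
\end{theorem}

\begin{proof}
Fix any Seifert surface $F$ for $R$, and trivialize $\cc_\omega$ over $S^3-F$. A class $z\in H_R$ then has a period $z(x)\in\cc$ on each loop $x$ in $S^3-F$.

Consider a curve $\gamma\subset S^3-F$ that represents a product of commutators $\prod_i[x_i,y_i]$ in $\pi_1(S^3-F)$. It has linking number zero with every curve on $F$, so surgery on $\gamma$ does not change the Seifert matrix of $F$. Since $F$ can be shrunk to a neighborhood of a graph, crossing changes of $\gamma$ can be made in $S^3-F$. We may therefore assume that $\gamma$ is unknotted in $S^3$.

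Let $V_\gamma$ be a tubular neighborhood of $\gamma$. Since $z(\gamma)=0$, we can represent each $z\in H_R$, linearly in $z$, by a form $a$ that vanishes near $V_\gamma$. Extending $a$ by zero over the new solid torus defines a linear map $z\mapsto z'$ from $H_R$ to $H_{R_m}$. Let $du=\beta(a)$ and set $\ell(z)=\int_\gamma u$. We claim that
\begin{equation}\label{eqtwist}
q(z')=q(z)+m\,\ell(z)^2.
\end{equation}

Let $\psi$ and $\varphi$ be the meridional and longitudinal coordinates on $\partial V_\gamma$, with period one, for the zero framing. Then $\int_{\partial V_\gamma}d\psi\wedge d\varphi=1$. Since $u$ is closed near $V_\gamma$, we may assume that $u=\ell\,d\varphi$ there. Let $\zeta$ be a closed 1--form on the exterior of $\gamma$ that equals $d\psi$ near the boundary. The form $u+m\ell\zeta$ has period zero on the slope $-1/m$, so it extends as a closed form over the new solid torus. We can use it to compute $q(z')$:
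$$q(z')=\int_{S^3-V_\gamma}(u+m\ell\zeta)\wedge du=q(z)+m\ell\int_{\partial V_\gamma}\zeta\wedge u=q(z)+m\ell^2.$$
This proves \eqref{eqtwist}.

The curve $\gamma$ bounds a singular surface in $S^3-F$ with a symplectic basis mapping to the $x_i$ and $y_i$, and $\ell(z)$ is the integral of $\beta(a)$ over this surface. By Riemann's bilinear relation,
$$\ell(z)=\pm\sum_i\operatorname{Im}\big(\,\overline{z(x_i)}\,z(y_i)\big).$$
Now take $x_i$ and $y_i$ to be homologous to the positive and negative pushoffs of a basis of $H_1(F)$. Then $z(y_i)=\omega^{\pm1}z(x_i)$, with the same sign for all $i$, and so
$$\ell(z)=\pm\operatorname{Im}(\omega)\sum_i|z(x_i)|^2.$$
We have $\operatorname{Im}(\omega)\ne0$, because $\Delta_R(\pm1)$ is odd. The classes $x_i-y_i$ form a basis of $H_1(S^3-F)$, because the intersection form of $F$ is unimodular. A nonzero $z$ restricts nontrivially to $S^3-F$, and therefore $\ell(z)\ne0$.

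Replacing the product of commutators with its $k$th power multiplies $\ell$ by $k$. For $k$ large we have $\ell(z)^2>|q(z)|$ for all $z\neq0$. By \eqref{eqtwist}, $q(z')$ is then nonzero, with the sign of $m$, for all $z\ne0$. In particular $z\mapsto z'$ is injective. It is an isomorphism, since $R$ and $R_m$ have the same nullity.

By additivity, the quartic form of $jR_m$ is definite too. So $\nu^\pm_{jR_m}(\omega)=2j\,\eta_R(\omega)$, where $\pm$ is the sign of $m$, and the inequality follows from Theorem A.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $R$ be the sum of $n$ copies of the square knot $T_{2,3}\#-T_{2,3}$, with its genus $2n$ Seifert surface, and let $\omega=e^{\pi i/3}$. Then $R$ is ribbon, $\sigma_R(\omega)=0$ and $\eta_R(\omega)=2n$. With $\gamma$ as in Theorem~\ref{thmrealize}, we get $g_4(jR_m)\ge jn$.

For the reverse inequality we use a consequence of Freedman's disk theorem \cite[Theorem 1]{fl1}. If a Seifert form of rank $2g$ restricts, on a summand of rank $2k$, to a matrix $V'$ with $\det(tV'-V'^T)=t^k$, then $g_4\le g-k$. The square knot has Seifert matrix $V\oplus-V$, with $V=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, in a basis $e_1,e_2,f_1,f_2$. On the span of $e_1+f_1$ and $e_2$ it restricts to $V'=\left(\begin{smallmatrix}0&1\\0&1\end{smallmatrix}\right)$, and $\det(tV'-V'^T)=t$. A Seifert form of $jR_m$ is the sum of $jn$ such forms. Thus $g_4(jR_m)\le2jn-jn$.

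Finally, attach a $-1$--framed 2--handle to $B^4$ along $\gamma$. The result is a punctured $\overline{\cc P}{}^2$, in which a ribbon disk for $R$ becomes a disk bounded by $R_1$. Instead, attach a $0$--framed handle along $\gamma$ and a $2$--framed handle along a meridian of $\gamma$. The result is a punctured $S^2\times S^2$. The effect on the boundary is $-1/2$ surgery on $\gamma$, so the disk is now bounded by $R_2$. In both cases the disk is null-homologous, since $R$ has linking number zero with the attaching circles. As $R_2$ is not slice, $\mathrm{sn}(R_2)=1$.
\end{proof}

\section{The stable 4--genus; an example contrasting $\nu^+$ and $r$.}\label{secapps}

The stable 4--genus is $g_{st}(K)=\lim g_4(jK)/j$. Livingston~\cite{liv2} asked whether it vanishes only on knots of finite concordance order. We do not answer that question, but Theorem A shows that $g_{st}$ is positive on a new class of knots.

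\begin{theorem}\label{thmstable}
Suppose that $\omega$ is a simple unit root of both $\Delta_{K_0}$ and $\Delta_{K_1}$, and is not a root of $\Delta_J$. Let $K=K_0\,\#\,J\,\#-K_1$. Assume that $c_{K_0}(\omega)>0$ and $c_{K_0}(\omega)>c_{K_1}(\omega)$, and set $p=\max\{c_{K_1}(\omega),0\}/c_{K_0}(\omega)$. Then
$$g_4(jK)\ \ge\ \tfrac j2\,\sigma_K(\omega)+j-\lfloor jp\rfloor\qquad\text{for all } j\ge1.$$
\end{theorem}

\begin{proof}
We have $H_{jK}=\cc^j\oplus\cc^j$, with coordinates $(x,y)$ in which
$$h=\pm|x|^2\pm|y|^2,\qquad q=c_{K_0}(\omega)\sum|x_i|^4-c_{K_1}(\omega)\sum|y_i|^4.$$
Let $k=\lfloor jp\rfloor+1$, so that $1\le k\le j$. Choose a generic subspace $Y\subset\cc^j$ of dimension $j-k+1$. Every nonzero $y\in Y$ has at least $k$ nonzero coordinates. Let $b$ be the $k$th largest of the numbers $|y_i|$. Define $y'$ by reducing to $b$ the modulus of each coordinate that exceeds $b$, keeping its argument. The map $y\mapsto y'$ is continuous and odd, and $y'\neq0$ if $y\ne0$. Since $kb^2\le|y'|^2$,
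$$\sum|y_i'|^4\le b^2|y'|^2\le|y'|^4/k.$$
Also $\sum|x_i|^4\ge|x|^4/j$. If $(x,y)\ne0$ and $h(x,y')=0$, then $|x|=|y'|\neq0$, and
$$q(x,y')\ge c_{K_0}(\omega)\Big(\frac1j-\frac pk\Big)|x|^4>0.$$
Thus $(x,y)\mapsto(x,y')$ takes the unit sphere of $\cc^j\oplus Y$ into $O^+$, and $\nu^+_{jK}(\omega)\ge2(2j-k+1)$. Since $\eta_{jK}(\omega)=2j$, the result follows from Theorem A.
\end{proof}

In particular, $g_{st}(K_0\#-K_1)>0$ whenever $c_{K_0}(\omega)\ne c_{K_1}(\omega)$ at a common simple unit root. If the signature at $\omega$ is nonzero this is classical, because at a simple root the signature is the average of its one-sided limits. If it is zero, interchange the two knots and take mirror images as needed, and apply Theorem~\ref{thmstable} with $J$ trivial.

\subsection{Example} Let $K=T_{2,3}\,\#\,6_2\,\#-T_{3,4}$, where $6_2$ has the chirality with signature $-2$. Write $\omega=e^{2\pi it}$, with $0<t\le\frac12$. The signature of $T_{2,3}$ drops by two at $t=\frac16$, and that of $T_{3,4}$ drops by two at each of $\frac1{12}$, $\frac16$ and $\frac5{12}$. The signature of $6_2$ drops by two at the point $t_0\approx0.219$ where $2\cos(2\pi t_0)=(3-\sqrt5)/2$. So $\sigma_K$ is $2$ on $(\frac1{12},t_0)$ and on $(\frac5{12},\frac12]$, and is $0$ on the other two intervals.

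Recall from~\cite{liv} how $r$ is computed for a knot. For each irreducible polynomial, one takes the discontinuities that occur at its roots, and adds the largest absolute value of the averaged signature to the largest absolute value of half the jump. Then $r$ is the maximum of these sums. At every discontinuity of $\sigma_K$ both quantities are $1$, so $r(w_K)=2$. By the main theorem of~\cite{liv}, the minimal rank of $4w_K$ is $8$. The rank of the Witt class therefore gives only $g_4(4K)\ge4$.

At $t=\frac16$ the two jumps cancel, and $\sigma_K(\omega)=2$. By Example~\ref{extorus}, $c_{T_{2,3}}(\omega)=\frac16$ and $c_{T_{3,4}}(\omega)=\frac1{12}$. Theorem~\ref{thmstable}, with $p=\frac12$, yields
$$g_4(jK)\ge\lceil 3j/2\rceil.$$
In particular $g_4(4K)\ge6$ and $g_4(K)\ge2$.

\vskip.1in
\noindent{\bf Comment} In fact $K$ has 4--genus two in both categories. The knot $T_{3,4}$ is the closure of the braid $\sigma_1^3\sigma_2\sigma_1^2\sigma_2^2$, so one crossing change converts it to $2T_{2,3}$. Also, $6_2\#-T_{2,3}$ is unknotted by one crossing change of each sign, so it bounds a smooth surface of genus one. The Ozsv\'ath--Szab\'o invariant $\tau$ and Rasmussen's invariant each give a lower bound of only one for $K$.

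\appendix
\section{The exterior of a surface}

Let $X$, and the surface of genus $g$ bounded by $K$, be as in Section~\ref{sechalf}. Form $X'$ by attaching a $0$--framed 2--handle to $X$ along $K$, so that $\partial X'=M$. Cap the surface with the core of the handle. The resulting closed surface has intersection number zero with every class in $H_2(X')$. It has a normal bundle \cite[Section 9.3]{fq}, which is therefore trivial. Let $W$ be the complement of an open tubular neighborhood.

The boundary of $W$ is $M\sqcup(\Sigma_g\times S^1)$, and a meridian of the core of the handle is homotopic in $W$ to $\mu$. Consider the exact sequence
$$H_2(X')\to H_2(X',W)\to H_1(W)\to H_1(X')=0.$$
The second group is infinite cyclic, generated by a normal disk. The first map is intersection with the surface, and so is zero. This proves (W1).

If $b=b_2(X)$, then $\chi(W)=(2+b)-(2-2g)=b+2g$. By Novikov additivity $\sign(W)=-b$. This proves (W2).

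For (W3) we use the 4--dimensional description of the Levine--Tristram signature; see \cite{cot, np}. If a compact oriented topological 4--manifold $W'$ has boundary $M$, and the abelianization $\pi_1(M)\to\zz$ extends over $W'$, then
$$\sign_\omega(W')-\sign(W')=\sigma_K(\omega).$$
This holds for every $\omega\neq1$, including the roots of $\Delta_K$. Indeed, the left side vanishes for closed manifolds over $\zz$, so it is independent of $W'$, and for the manifold built from a pushed-in Seifert surface the twisted form is the Levine--Tristram form.

Choose the product structure on $\Sigma_g\times S^1$ so that $H_1(\Sigma_g)\to H_1(W)$ is zero. Let $W'$ be the result of gluing to $W$ the product of a handlebody and $S^1$. That product has an orientation reversing homeomorphism commuting with the map to $S^1$, so both of its signatures vanish. Now (W3) follows from Novikov additivity.

Finally, a compact topological manifold has the homotopy type of a finite simplicial complex $Z_0$, by West's theorem~\cite{west}. Triangulate $\partial W$ smoothly, and approximate the map $\partial W\to Z_0$ by a simplicial map. Its simplicial mapping cylinder is a complex $Z$ as in (W4).

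\begin{thebibliography}{99}

\bibitem{bj} D. Borisov and D. Joyce, {\it Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. 21 (2017).

\bibitem{cha} J. C. Cha, {\it Topological minimal genus and $L^2$--signatures}, Algebr. Geom. Topol. 8 (2008).

\bibitem{cmp} J. C. Cha, A. N. Miller and M. Powell, {\it Two-solvable and two-bipolar knots with large four-genera}, Math. Res. Lett. 28 (2021).

\bibitem{cot} T. Cochran, K. Orr and P. Teichner, {\it Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004).

\bibitem{cn} A. Conway and M. Nagel, {\it Stably slice disks of links}, J. Topol. 13 (2020).

\bibitem{ds} A. Daemi and C. Scaduto, {\it Chern--Simons functional, singular instantons, and the 4--dimensional clasp number}, J. Eur. Math. Soc. 26 (2024).

\bibitem{don} S. Donaldson, {\it An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).

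\bibitem{dupont} J. Dupont, {\it Curvature and characteristic classes}, Lecture Notes in Math. 640, Springer, 1978.

\bibitem{fl1} P. Feller and L. Lewark, {\it On classical upper bounds for slice genera}, Selecta Math. 24 (2018); arXiv:1611.02679.

\bibitem{fl2} P. Feller and L. Lewark, {\it Balanced algebraic unknotting, linking forms, and surfaces in three- and four-space}, arXiv:1905.08305.

\bibitem{fs} R. Fintushel and R. Stern, {\it Pseudofree orbifolds}, Ann. of Math. 122 (1985).

\bibitem{fq} M. Freedman and F. Quinn, {\it Topology of 4--manifolds}, Princeton University Press, 1990.

\bibitem{fk} C. Frohman and E. Klassen, {\it Deforming representations of knot groups in $SU(2)$}, Comment. Math. Helv. 66 (1991).

\bibitem{gilmer} P. Gilmer, {\it On the slice genus of knots}, Invent. Math. 66 (1982).

\bibitem{herald} C. Herald, {\it Existence of irreducible representations for knot complements with nonconstant equivariant signature}, Math. Ann. 309 (1997).

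\bibitem{imori} H. Imori, {\it Instanton knot invariants with rational holonomy parameters and an application for torus knot groups}, arXiv:2108.13998.

\bibitem{liv} C. Livingston, {\it Knot 4--genus and the rank of classes in $W(\qq(t))$}, Pacific J. Math. 252 (2011); arXiv:0912.1022.

\bibitem{liv2} C. Livingston, {\it The stable 4--genus of knots}, Algebr. Geom. Topol. 10 (2010).

\bibitem{mccoy} D. McCoy, {\it Null-homologous twisting and the algebraic genus}, arXiv:1908.04043.

\bibitem{milnor} J. Milnor, {\it Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem{murasugi} K. Murasugi, {\it On a certain numerical invariant of link types}, Trans. Amer. Math. Soc. 117 (1965).

\bibitem{np} M. Nagel and M. Powell, {\it Concordance invariance of Levine--Tristram signatures of links}, Doc. Math. 22 (2017).

\bibitem{ot} J. Oh and R. Thomas, {\it Counting sheaves on Calabi--Yau 4--folds, I}, Duke Math. J. 172 (2023).

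\bibitem{tristram} A. Tristram, {\it Some cobordism invariants for links}, Proc. Cambridge Philos. Soc. 66 (1969).

\bibitem{west} J. West, {\it Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. 106 (1977).

\bibitem{whitehead} J. H. C. Whitehead, {\it An expression of Hopf's invariant as an integral}, Proc. Nat. Acad. Sci. U.S.A. 33 (1947).

\bibitem{whitney} H. Whitney, {\it Geometric integration theory}, Princeton University Press, 1957.

\end{thebibliography}

\end{document}
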